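# Summing small-divisor series beyond Borel: two and three frequencies, but not four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the perturbation series for response solutions of strongly dissipative systems and the Lindstedt series for hyperbolic resonant tori. For quasi-periodic motions, Borel summability was known only for two frequencies whose ratio is of constant type. We show that it generically fails in every other case. We then construct an extension of Borel summation that sums both series to the true solution for every Diophantine vector with at most three components. For almost every vector with four or more components, no summation method can do this for all the dissipative systems considered. The same construction places the Siegel linearization in a quasianalytic class at every Diophantine multiplier.

## 1. Introduction

Throughout, $\omega\in\mathbb R^d$ is Diophantine: $|\omega\cdot\nu|\ge\gamma_0|\nu|^{-\tau}$ for $\nu\in\mathbb Z^d\setminus\{0\}$, with $\gamma_0>0$ and $\tau\ge1$. Put $D=\omega\cdot\partial_\psi$, and let $\langle\cdot\rangle$ be the mean on $\mathbb T^d$. Let $\mathcal A_\sigma$ be the space of scalar, vector or matrix functions with $\|u\|_\sigma=\sum_\nu|u_\nu|e^{\sigma|\nu|}<\infty$. We study two problems with real-analytic data.

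**(D) Strong dissipation.** Consider
$$\varepsilon\ddot x+\dot x+\varepsilon g(x)=\varepsilon f(\omega t),\qquad x\in\mathbb R^m .$$
Assume that $g(x_0)=\langle f\rangle$ and that $g'(x_0)$ is diagonalizable with real nonzero eigenvalues. A response solution $x=x_0+u(\omega t)$ is given by a zero of
$$\Phi(u)=\varepsilon D^2u+Du+\varepsilon\,(g(x_0+u)-f).$$

**(H) Hyperbolic resonant tori.** Consider
$$\ddot q+\varepsilon^2\nabla W(q)=0,\qquad q=(\alpha,\beta)\in\mathbb T^d\times\mathbb T^m .$$
Let $\beta_0$ be a nondegenerate maximum of $\overline W(\beta)=\langle W(\cdot,\beta)\rangle$, and put $q_0(\psi)=(\psi,\beta_0)$. An invariant torus $q=q_0+u$ is given by a zero of
$$\Phi(u)=D^2u+\varepsilon^2\nabla W(q_0+u).$$
We call $u=(u_\alpha,u_\beta)$ *normalized* if $\langle u_\alpha\rangle=0$. In (D), every $u$ counts as normalized.

Each problem has a unique normalized formal solution $\hat u=\sum_{k\ge1}u_k\varepsilon^k$ of the form given in Lemma 4. The question is whether a summation method, acting on a numerical series such as $\hat u(0)$ and knowing nothing of the equation, returns the true solution.

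### Previous results

Gentile, Bartuccelli and Deane [1] proved Borel summability for (D) with $m=d=1$. For $d\ge2$ they constructed a solution by a multiscale resummation of diagrams. They could not identify this procedure with Borel summation, and they left its uniqueness and the divergence of the series open. The same questions arise for (H), where the series was studied in [3, 5] and is "widely believed to be divergent" [4].

To my knowledge, the best summability results are those of Costin, Gallavotti, Gentile and Giuliani [4] for (H), and of [2] for (D). They give Borel summability when $d=2$ and $\tau=1$, a set of frequencies of measure zero; see also [6, §9]. Later work gives analyticity domains and fixed-point constructions for (D) [7, 8], and Gevrey bounds for related series [9]. It does not give a summation method.

Herman [10] raised a parallel question for one-dimensional small-divisor problems: is the solution, as a function of the multiplier, determined by its Taylor series at a Diophantine point? He remarked that even the solution of the linearized equation "does not seem to belong to any quasianalytic class". For that equation, Marmi and Sauzin [11] excluded the quasianalytic Carleman classes at quadratic irrationals, and obtained a special form of quasianalyticity at points of constant type. For nonlinear problems, uniqueness is known from values on a set of positive length [12, 13].

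### The summation method

Let $\mathbb D_r=\{|\varepsilon|<r\}$, and let $H_\rho=\{\operatorname{Re}\varepsilon^{-1}>\rho^{-1}\}$ be the disc with diameter $(0,\rho)$.

A *window* of radius $r$ and defect $\eta$ is a set $\Omega=\{\varphi>-1\}$, where $\varphi:\mathbb D_r\to[-1,0]$ is continuous and subharmonic and $\varphi(r/2)\ge-\eta$. We call $\varphi$ its *barrier*. For small $\eta$, a window is a disc with holes of small harmonic measure.

Fix a set $\mathcal R\subset(0,1)$ accumulating at $0$.

**Definition.** The class $\mathcal Q(\mathcal R)$ consists of the germs at $0$ of bounded holomorphic functions $F$ on some $H_\rho$, with values in a Banach space, that satisfy the following conditions.

**(i)** There are a series $\hat F=\sum a_k\varepsilon^k$ and constants $C,s\ge1$ such that
$$\Big|F(\varepsilon)-\sum_{k<n}a_k\varepsilon^k\Big|\le(Cn^s|\varepsilon|)^n\qquad(n\ge1,\ \varepsilon\in H_\rho).$$

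**(ii)** There is $\kappa\in(0,1]$ such that, for every $\eta>0$, there are $c,R_0>0$ with this property. Whenever $R\in\mathcal R$ and $0<r\le R\le R_0$, there are a window $\Omega$ of radius $r$ and defect $\eta$, and a holomorphic $F_r$ on $\Omega$, such that $|F_r-a_0|\le\eta$ and
$$|F-F_r|\le e^{-c\,h(r,R)}\ \text{ on }\Omega\cap H_\rho,\qquad h(r,R):=R^{\kappa-1}r^{-\kappa}.$$

Note that $r^{-\kappa}\le h(r,R)\le1/r$ and $h(R,R)=1/R$. Decreasing $\kappa$ or $c$ weakens (ii). Condition (i) with $s=1$ is Nevanlinna's characterization of Borel sums [14]. For $s>1$, condition (i) alone does not determine $F$ from $\hat F$.

**Theorem 1.** The class $\mathcal Q(\mathcal R)$ contains all Borel sums in Nevanlinna's sense. It is closed under forming tuples and under composition with maps holomorphic near $a_0$. It is quasianalytic: $\hat F=0$ implies $F=0$.

Thus $\mathcal S_{\mathcal R}:\hat F\mapsto F$ is a well-defined summation method. It extends Borel summation and respects sums, products and analytic substitutions.

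### Main results

**Theorem 2.** Let $d\le3$ and let $\omega$ be any Diophantine vector. There is a set $\mathcal R$, depending only on $\omega$, with the following property. For every system (D) or (H), the series $\hat u$ is $\mathcal S_{\mathcal R}$-summable in some $\mathcal A_\sigma$ with $\sigma>0$, and its sum solves $\Phi(u)=0$.

For small $\varepsilon>0$ the sum is real. It coincides there with any normalized solution that is asymptotic to $\hat u$ in some $\mathcal A_{\sigma'}$, $\sigma'>0$.

If $d\le2$ or $\tau<3$, and hence for almost every $\omega$, one can take $\mathcal R=(0,1)$. The method is then independent of $\omega$ as well.

Theorems 1 and 2 have an immediate consequence that does not mention the class $\mathcal Q$.

**Corollary.** Take finitely many of these solutions, with the same Diophantine $\omega$ and $d\le3$. Every analytic relation among $\varepsilon$ and their values, derivatives or Fourier coefficients that holds to all orders in $\varepsilon$ holds exactly.

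The next theorem shows that Borel summation cannot give Theorem 2, and that the bound $d\le3$ is sharp.

**Theorem 3.**

**(a)** In (D), take $m=1$, fix $g$ and $x_0$, and put $f=g(x_0)+\phi$. In (H), fix $\overline W$ and $\beta_0$, and put $W=\overline W+\phi$. Let $\phi$ range over the real functions with $\|\phi\|_\sigma<\infty$ and zero mean over $\mathbb T^d$, for a fixed $\sigma>0$.

Suppose that $s\ge0$, and that a bound $|u_k(0)|\le C_\phi^k\,k!^s$ for all $k$ holds on a nonmeagre set of $\phi$. Then $|\omega\cdot\nu|\ge c|\nu|^{-s}$ for all $\nu\ne0$. In (D), also $s\ge1$.

Consequently, for $d\ge2$ both series generically diverge. They are generically not Borel summable unless $d=2$ and $\omega_1/\omega_2$ is of constant type.

**(b)** For $d\ge4$ and almost every $\omega$, there is a real-analytic $f$ of zero mean such that the response solution of $\varepsilon\ddot x+\dot x+\varepsilon x=\varepsilon f(\omega t)$ satisfies
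$$u_k(0)=0\ \text{ for all }k,\qquad x(0)>0\ \text{ for all }\varepsilon>0 .$$
No summation method can give the correct value of $x(0)$ both for this $f$ and for $f=0$.

Finally, we answer Herman's question for the Siegel problem.

**Theorem 4.** Let $G(z)=z+\sum_{k\ge2}g_kz^k$ converge near $0$, let $\alpha\in\mathbb R$ be Diophantine, and put $q=e^{2\pi i\alpha-\varepsilon}$. Let $\Theta(z)=z+O(z^2)$ solve $\Theta(qz)=qG(\Theta(z))$. For each sufficiently small $z$, the function $\varepsilon\mapsto\Theta(z)$ belongs to $\mathcal Q((0,1))$. So does the solution $\sum_{k\ge2} g_kz^k/(q^{k-1}-1)$ of the linearized equation.

There are two limitations. The method $\mathcal S_{\mathcal R}$ is defined by a uniqueness theorem, and I give no integral formula for it. The example in Theorem 3(b) is linear, so it does not decide the question for (H), or for a prescribed nonlinear $g$, when $d\ge4$.

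**Idea of the proof.** To solve the equation on $\mathbb D_r$ with error $e^{-N}$, one meets about $N^{d-1}r$ resonant modes. Together they create holes of harmonic measure about $N^{d-2}r$. For $d\le3$ this stays small up to $N=c/r$, which is exactly the accuracy that forces uniqueness on $H_\rho$.

The use of small holes goes back to Borel and Gonchar; Krikorian's no-screening principle [15] is a related tool in KAM theory. I also borrow subharmonic determinant estimates from Bourgain [16], the tangent frame of the parameterization method [17], and, for Theorem 3(a), the polynomial argument of Ilyashenko and Pérez-Marco [18].

## 2. Proof of Theorem 1

**Lemma 1.** Let $\varphi$ be the barrier of $\Omega$, let $\Delta$ be holomorphic on $\Omega$ with $|\Delta|\le1$, and let $K>0$. Then
$$w=\max(\varphi+K^{-1}\log|\Delta|,\,-1),$$
extended by $-1$ outside $\Omega$, is continuous and subharmonic on $\mathbb D_r$.

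*Proof.* Both properties are clear in $\Omega$. At other points, continuity follows from $-1\le w\le\varphi$, and the sub-mean inequality holds because $w$ attains its minimum there. ∎

Put $\vartheta(\ell)=\log(5/4)/\log(4e/\ell)$.

**Lemma 2.** Let $w\le0$ be continuous and subharmonic on $\mathbb D_r$. Let $E\subset[0,r/2]$ be compact with length $|E|\ge\ell r$, and let $\zeta:E\to\mathbb C$ be continuous with $|\zeta(t)|=t$. If $w\le-a<0$ on $\zeta(E)$, then $w\le-a\vartheta(\ell)$ on $\overline{\mathbb D}_{r/2}$.

*Proof.* Take $r=1$ and consider the Green potential
$$\mathcal G(z)=\frac1{|E|}\int_E\log\left|\frac{1-\overline{\zeta(t)}z}{z-\zeta(t)}\right|dt .$$
Since $|z-\zeta(t)|\ge\big||z|-t\big|$, we have $0\le\mathcal G\le\log(4e/\ell)$. For $|z|\le1/2$, the integrand is at least $\log(5/4)$. The maximum principle on $\mathbb D_1\setminus\zeta(E)$ gives $w+a\mathcal G/\log(4e/\ell)\le0$. ∎

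**Borel sums and closure.** Suppose (i) holds with $s=1$. Then (ii) holds with $\kappa=1$ and $\varphi=0$, taking for $F_r$ the partial sum with $n=\lfloor1/(eCr)\rfloor$.

For a pair of functions, use the barrier $\max(\varphi_1+\varphi_2,-1)$ and the smaller values of $\kappa$ and $c$.

Let $\Psi$ be holomorphic near $a_0$. It is Lipschitz near $a_0$, so $\Psi\circ F_r$ verifies (ii) for $\Psi\circ F$. For (i), compose $\Psi$ with the $n$-th partial sum, which stays near $a_0$ on a disc of radius $cn^{-s}$, and apply Cauchy's estimates. For $|\varepsilon|\ge cn^{-s}/2$, (i) follows from boundedness and the resulting bounds on the coefficients.

**Quasianalyticity.** Let $\hat F=0$. By applying linear functionals, we may assume that $F$ is scalar. Shrink $\rho$ so that $|F|\le1/3$. Put
$$U(t)=\inf_{0<t'\le t}\log\frac1{|F(t')|}.$$
Decrease $\kappa$ so that $\kappa<1/s$. Optimizing over $n$ in (i) gives $U(t)\ge t^{-\kappa}$ for small $t$.

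Choose $\delta\in(0,1/4)$ so small that $\theta:=\vartheta(\delta)\ge8(2\delta)^\kappa$. Choose $\eta<\frac12\theta\,\vartheta(1/8)$, and take $c\le1$ from (ii). Fix a small $R\in\mathcal R$. For $r\le R$, set
$$K(r)=\min\{U(\delta r),\,c\,h(r,R)\}.$$
This function is nonincreasing in $r$.

*Step 1: smallness propagates across a window.* Let $\varphi$, $\Omega$ and $F_r$ be given by (ii). On $\Omega\cap(0,\delta r]$ we have $|F_r/2|\le e^{-K(r)}$. Apply Lemma 1 with $\Delta=F_r/2$ and $K=K(r)$. The resulting $w$ equals $-1$ on $[0,\delta r]$, so Lemma 2 gives $w\le-\theta$ on $\overline{\mathbb D}_{r/2}$.

At points of $H_\rho\cap\overline{\mathbb D}_{r/2}$ where $\varphi>-\theta/2$, it follows that $|F|\le3e^{-\theta K(r)/2}$. Multiplying this by $|F|\le1/3$, we obtain
$$|F(\varepsilon)|\le e^{-\theta K(r)/4}\quad\text{if }\varepsilon\in H_\rho,\ |\varepsilon|\le r/2,\ \varphi(\varepsilon)>-\theta/2. \tag{1}$$

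*Step 2: iteration over scales.* The point $r/2$ satisfies the conditions in (1). Using this for every radius up to $r$ gives $U(r/2)\ge\theta K(r)/4$.

Put $V(r)=K(r)/(c\,h(r,R))$. Replacing $r$ by $2\delta r$ in the last inequality, and using the choice of $\delta$, we get
$$V(r)\ge\min\{1,\,2V(2\delta r)\}. \tag{2}$$
The bound $U(t)\ge t^{-\kappa}$ gives $V(r)\ge R$ for all $r\le R$. Iterating (2) therefore yields $V(R)=1$, that is, $K(R)=c/R$.

*Step 3: the logarithmic integral.* Parametrize the upper half of $\partial H_{\rho/2}$ by $\zeta(t)$ with $|\zeta(t)|=t$. Let $\varphi$ be the barrier for $r=R$. The set of $t\in[R/4,R/2]$ with $\varphi(\zeta(t))\le-\theta/2$ has length less than $R/8$. Otherwise Lemma 2 would give $\varphi(R/2)<-\eta$. Hence, by (1),
$$\int_{\zeta([R/4,R/2])}\log|F|\,|d\varepsilon|\le-\frac R8\cdot\frac{\theta c}{4R}=-\frac{\theta c}{32}.$$
There are infinitely many disjoint arcs of this kind, so $\int_{\partial H_{\rho/2}}\log|F|=-\infty$. Since $F$ is holomorphic in this disc and continuous on its closure, $F=0$. ∎

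**Remark.** For $\mathcal R=(0,1)$ the proof gives a rate. Suppose only that $a_0=\dots=a_{n-1}=0$. Then $U(t)\ge t^{-\kappa}$ for small $t\ge n^{-s}$. By (2), $V(R)=1$ for small $R\ge n^{-b}$, with some $b>0$. Step 3 then applies to a number of arcs proportional to $\log n$. Thus $|F|\le Cn^{-c'}$ on each compact subset of $H_{\rho/2}$, where $C$ and $c'>0$ depend only on that subset and on the constants in the definition. Given those constants, finitely many coefficients determine the sum to any prescribed accuracy.

## 3. Counting resonances

This is the only part of the proof of Theorem 2 that uses $d\le3$. Given $K_0>0$, put
$$n(N,r)=\#\{\nu\in\mathbb Z^d:\ |\nu|\le N,\ |\omega\cdot\nu|\le K_0r\}.$$

**Lemma 3.** Let $d\le3$. There are $\kappa\in(0,1)$ and $\mathcal R$, depending only on $\omega$, and $C=C(\omega,K_0)$, such that
$$n(N,r)\le C\Big(1+Nr^\kappa+\frac{N^2}{h(r,R)}\Big)\qquad(N\ge1,\ 0<r\le R\in\mathcal R).$$
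If $d\le2$ or $\tau<3$, one can take $\mathcal R=(0,1)$.

*Proof.* We shall always choose $\kappa\le1/\tau$. Let $Z$ be the set being counted.

If $Z$ has rank at most one, the Diophantine condition gives $\#Z\le1+CNr^{1/\tau}$.

For higher rank, we use Blichfeldt's inequality. If $n$ points of a lattice of rank $j$ and covolume $\Delta$ have a $j$-dimensional convex hull of volume $V$, then $n\le j+j!\,V/\Delta$. Indeed, the hull can be triangulated into at least $n-j$ lattice simplices.

If $Z$ has rank $d\in\{2,3\}$, this gives $\#Z\le d+CN^{d-1}r$, which suffices.

The remaining case is $d=3$ with $Z$ of rank two. Then $Z\subset p^\perp$ for a primitive $p\in\mathbb Z^3$. Put $\varrho(p)=|\omega\times p|$. The lattice $\mathbb Z^3\cap p^\perp$ has covolume $|p|$, and the functional $\nu\mapsto\omega\cdot\nu$ has norm $\varrho(p)/|p|$ on $p^\perp$. Hence
$$\#Z\le2+8N\min\{N/|p|,\ K_0r/\varrho(p)\}.$$
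It is therefore enough to arrange that
$$\varrho(p)<r^{1-\kappa},\quad r\le R\in\mathcal R\quad\Longrightarrow\quad|p|\ge c\,h(r,R). \tag{3}$$

*Case $\tau<3$.* By Minkowski's theorem, there is a nonzero integer vector $\nu\perp p$ with $|\nu|\le2|p|^{1/2}$. The Diophantine condition then gives $\varrho(p)\ge c|p|^{-(\tau-1)/2}$. Take $\kappa=\min\{1/\tau,(3-\tau)/2\}$. The hypothesis of (3) implies $|p|\ge c/r$, so (3) holds with $\mathcal R=(0,1)$.

*General $\tau$.* Take $\kappa=1/(\tau+1)$. For large $Q$, let $p_0$ minimize $\varrho$ among the nonzero integer vectors of length at most $Q$. The minimum $\varrho_0$ is positive, and it tends to zero as $Q\to\infty$ by Dirichlet's theorem. Let $\mathcal R$ consist of the numbers $R=\varrho_0^{1+1/\tau}$ obtained in this way.

Suppose that $\varrho(p)<r^{1-\kappa}\le R^{1-\kappa}=\varrho_0$. Then $|p|>|p_0|$, and so $p$ is not parallel to $p_0$. Put $\nu=p_0\times p\ne0$. Splitting both vectors into components parallel and orthogonal to $\omega$ gives
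$$|\nu|\le C|p|\varrho_0,\qquad|\omega\cdot\nu|\le C\varrho_0\,\varrho(p).$$
The Diophantine condition now yields
$$|p|\ge c\,\varrho_0^{-1-1/\tau}\varrho(p)^{-1/\tau}\ge cR^{-1}r^{-\kappa}\ge c\,h(r,R).\qquad∎$$

## 4. The solution on the tangent disc

In this section $d$ is arbitrary. Fix $\sigma_0\in(0,1)$ so small that $f\in\mathcal A_{7\sigma_0}$ in (D), and that $u\mapsto g(x_0+u)$, respectively $u\mapsto\nabla W(q_0+u)$, is bounded and holomorphic on a fixed ball of $\mathcal A_\sigma$, uniformly for $0\le\sigma\le7\sigma_0$. This is possible by Taylor expansion, since the scalar space $\mathcal A_\sigma$ is a Banach algebra.

Let $D^{-1}$ be the inverse of $D$ on functions of zero mean, extended by zero on constants. Each of $D$, $\partial_\psi$ and $D^{-1}$ maps $\mathcal A_\sigma$ to $\mathcal A_{\sigma-\delta}$ with norm at most $C\delta^{-\tau}$. Put
$$[u]_\sigma=\sum_\nu(1+|\nu|)^3|u_\nu|e^{\sigma|\nu|}.$$
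Let $l=1$ in (D) and $l=2$ in (H).

In (H), write $q=q_0+u$ and $T=\partial_\psi q$. Integration by parts gives, for every $u$,
$$\langle T^t\Phi(u)\rangle=0. \tag{4}$$
Transposes never include complex conjugation.

**Lemma 4.** There is a unique normalized formal solution $\hat u=\sum_{k\ge l}u_k\varepsilon^k$, and $[u_k]_{4\sigma_0}\le(Ck^s)^k$ for some $s$. The partial sums $u^{(n)}=\sum_{k<n}u_k\varepsilon^k$ satisfy
$$[u^{(n)}]_{4\sigma_0}\le C_0|\varepsilon|^l,\qquad\|\Phi(u^{(n)})\|_{4\sigma_0}\le(Cn^s|\varepsilon|)^n\qquad\text{for }|\varepsilon|\le c_1n^{-s}.$$

*Proof.* Write $u=\varepsilon^ly$ and $\tilde y=y-\langle y\rangle$. In (D), the equation is equivalent to
$$\tilde y=D^{-1}\big(f-g(x_0+\varepsilon y)\big)-\varepsilon Dy,$$
$$\langle y\rangle=-\varepsilon^{-1}g'(x_0)^{-1}\big\langle g(x_0+\varepsilon y)-g(x_0)-\varepsilon g'(x_0)y\big\rangle .$$

In (H), the nonzero modes give $\tilde y=-D^{-2}\nabla W(q_0+\varepsilon^2y)$. The mean of the $\beta$-equation gives
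$$\overline W''(\beta_0)\langle y_\beta\rangle=-\langle\nabla W_\beta(q_0)\tilde y\rangle+O(\varepsilon^2),$$
into which we substitute the expression for $\tilde y$. The mean of the $\alpha$-equation follows from the other equations by (4).

Both problems thus take the form
$$y=y_0+\varepsilon\,\mathcal N(\varepsilon,y). \tag{5}$$
Here $\mathcal N$ is holomorphic, and $\|\mathcal N\|_{\sigma-\delta}\le C\delta^{-s}$ when $\varepsilon$ is small, $\sigma\le6\sigma_0$ and $\|y-y_0\|_\sigma\le1$.

Iterate (5) $n$ times, with $\delta=\sigma_0/n$ and $|\varepsilon|\le cn^{-s}$. The result is bounded in $\mathcal A_{5\sigma_0}$ and agrees with the unique formal solution through order $n$. Cauchy's estimate gives the bound on $u_k$, and summation gives the bound on $u^{(n)}$. Finally, $\Phi(u^{(n)})$ is bounded for $|\varepsilon|\le c_1n^{-s}$ and vanishes to order $n$, so Schwarz's lemma applies. ∎

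Call $u$ *admissible at width $\sigma$* if it is normalized and $[u]_\sigma\le2C_0|\varepsilon|^l$. The next lemma reduces a Newton step for either problem to a single kind of linear equation.

**Lemma 5.** There is an operator
$$\Lambda=\mu D^2+\varepsilon^{-1}D+A,$$
where $\mu\in\{0,1\}$ and $A$ is a constant diagonalizable matrix with real nonzero eigenvalues, and there are constants $C,\rho>0$ and $p\in\mathbb N$, with the following property.

Let $\varepsilon\ne0$ be small, let $u$ be admissible at width $\sigma\le4\sigma_0$, and let $0<\delta\le\sigma/4$. Put
$$E=\Phi(u),\qquad L=\Phi'(u),\qquad K=C(|\varepsilon|\delta)^{-p}.$$
Then there are an operator $B$, a function $\xi$, and an affine map $y\mapsto v$ with normalized values, all holomorphic in $(\varepsilon,u)$, such that:

**(a)** $\|B\|\le C|\varepsilon|$ on every $\mathcal A_{\sigma'}$ with $0\le\sigma'\le\sigma$, and $\|\xi\|_{\sigma-\delta}\le K\|E\|_\sigma$.

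**(b)** With $b=\|E\|_\sigma+\|y\|_{\sigma-\delta}$, we have $[v]_{\sigma-3\delta}\le Kb$. If $Kb\le|\varepsilon|$, then
$$\|\Phi(u+v)\|_{\sigma-3\delta}\le K\big(\|(\Lambda+B)y-\xi\|_{\sigma-2\delta}+b^2\big).$$

**(c)** If $\varepsilon\in H_\rho$, then $\|(\Lambda+B)^{-1}\|\le|\varepsilon|^{-1}$ on the spaces in (a). If moreover $E=0$, then $\|v'\|_{\sigma-\delta}\le K\|Lv'\|_\sigma$ for every normalized $v'$ with $[v']_\sigma<\infty$.

*Proof.* First consider any $\Lambda$ of the stated form. Its symbol has eigenvalues $a-\mu\lambda^2+i\lambda/\varepsilon$, where $\lambda=\omega\cdot\nu$ and $a$ is an eigenvalue of $A$. If $|\lambda|\le|a\varepsilon|/4$, the modulus is at least $|a|/2$. Otherwise we use the imaginary part, which is $\lambda\operatorname{Re}\varepsilon^{-1}$. Thus
$$\|\Lambda^{-1}\|\le\frac C{|\varepsilon|\operatorname{Re}\varepsilon^{-1}}\qquad(\operatorname{Re}\varepsilon>0). \tag{6}$$
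On $H_\rho$ this is at most $C\rho/|\varepsilon|$. For small $\rho$, the first claim of (c) therefore follows from (a) by a Neumann series.

In (D), take $\mu=1$, $A=g'(x_0)$, $B=g'(x_0+u)-A$, $\xi=-E/\varepsilon$ and $v=y$. Then $L=\varepsilon(\Lambda+B)$, and all the claims follow.

In (H), $L=D^2+\varepsilon^2W''(q)$ and $LT=\partial_\psi E$. Put
$$G=T^tT,\qquad Y_0=(0,I_m)^t,\qquad Y=Y_0-TG^{-1}T^tY_0,\qquad S=Y^tDT .$$
Then $T^tY=0$ and $S=O(\varepsilon^2)$ in $\mathcal A_\sigma$. The matrix $(T\ Y)-I$ and its first two derivatives are also $O(\varepsilon^2)$. Since $Y_0^tY=I-(\partial_\psi u_\beta)G^{-1}(\partial_\psi u_\beta)^t$, we have $Y^tD^2Y=O(\varepsilon^4)$.

The matrix $\Xi=T^tDT-(DT)^tT$ has entries $\partial_j(\partial_iq\cdot Du)-\partial_i(\partial_jq\cdot Du)$, so its mean is zero. Therefore
$$\Xi=D^{-1}\big(T^t\partial_\psi E-(\partial_\psi E)^tT\big).$$
For $v=Tw+Yz$, direct computation gives
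$$\begin{aligned}T^tLv&=D(GDw-2S^tz)+\{D(\Xi w)+(\partial_\psi E)^tv\},\\ Y^tLv&=Y^tL(Yz)+2SDw+\{Y^t(\partial_\psi E)w\}.\end{aligned} \tag{7}$$

Drop the terms in braces and prescribe right-hand sides $\chi_1=-T^tE$ and $\chi_2=-Y^tE$. By (4), $\langle\chi_1\rangle=0$. The first equation is then equivalent to
$$Dw=\mathcal P(2S^tz+D^{-1}\chi_1),\qquad\mathcal Pk:=G^{-1}\big(k-\langle G^{-1}\rangle^{-1}\langle G^{-1}k\rangle\big). \tag{8}$$
The right-hand side has zero mean. So (8) determines $w$ up to a constant, and exactly one choice of the constant makes $v$ normalized.

Insert (8) into the second equation and multiply by $(Y^tY)^{-1}$. We obtain
$$D^2z+B_1Dz+\varepsilon^2\big(W_{\beta\beta}(q_0)+B_0\big)z=\chi, \tag{9}$$
where $\chi=(Y^tY)^{-1}(\chi_2-2S\mathcal PD^{-1}\chi_1)$. By the estimates above, $B_0$ and $B_1$ are bounded operators of norm $O(|\varepsilon|^2)$ on each $\mathcal A_{\sigma'}$.

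For the pair $(z,\varepsilon^{-1}Dz)$, equation (9) becomes a first-order system. Its right-hand side is $(0,\varepsilon^{-2}\chi)$, and its operator is
$$\varepsilon^{-1}D+M+O(\varepsilon),\qquad M=\begin{pmatrix}0&-I\\W_{\beta\beta}(q_0)&0\end{pmatrix}.$$
Let $\mu=0$ and $A=\langle M\rangle$. Since $\overline W''(\beta_0)<0$, the matrix $A$ is diagonalizable with real nonzero eigenvalues. Conjugation by $Z=I-\varepsilon D^{-1}M$ turns the system into
$$(\Lambda+B)y=\xi,\qquad B=O(\varepsilon),\qquad\xi=Z^{-1}(0,\varepsilon^{-2}\chi).$$
This proves (a).

Given any $y$, let $z$ be the first block of $Zy$, define $w$ by (8) and the normalization, and put $v=Tw+Yz$. If $(r_1,r_2)=Z((\Lambda+B)y-\xi)$, the error in (9) is $\varepsilon^2r_2+\varepsilon(D+B_1)r_1$. The terms in braces in (7) are bilinear in $E$ and $(w,v)$. Also $\Phi(u+v)=E+Lv+O(v^2)$. Only a bounded number of derivatives, operators $D^{-1}$ and factors $\varepsilon^{-1}$ occur. Hence (b) holds for suitable $C$ and $p$.

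If $E=0$, the terms in braces vanish. The same reduction, with $\chi_1=T^tLv'$ and $\chi_2=Y^tLv'$, is then exact; here $\langle\chi_1\rangle=0$ by (7). It recovers $v'$ from $Lv'$, which proves the second claim of (c). ∎

Put $P=3p+3$ and $u^*=u^{(4P)}$.

**Proposition 6.** For small $\rho$, there is a holomorphic family $u:H_\rho\to\mathcal A_{2\sigma_0}$ of normalized solutions that satisfies (i) with series $\hat u$. If $\varepsilon\in H_\rho$ and $u'$ is normalized with $[u'-u^*]_{3\sigma_0}\le|\varepsilon|^{3P}$, then
$$\|u'-u(\varepsilon)\|_{2\sigma_0}\le|\varepsilon|^{-P}\|\Phi(u')\|_{3\sigma_0}. \tag{10}$$

*Proof.* Start from $u'$, whose error is $e_0=\|\Phi(u')\|_{3\sigma_0}\le C|\varepsilon|^{3P}$. Apply Lemma 5 repeatedly, with $y=(\Lambda+B)^{-1}\xi$ and $\delta_j=2^{-j}\sigma_0/6$. The errors $e_j$ and the corrections $v_j$ satisfy
$$e_{j+1}\le C(2^j/|\varepsilon|)^{P-1}e_j^2,\qquad[v_j]\le C(2^j/|\varepsilon|)^{P-1}e_j .$$
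By induction, $e_j\le2^{-Pj}e_0$ and all iterates are admissible. They converge to a solution $u''$ with $[u''-u']_{2\sigma_0}\le|\varepsilon|^{-P}e_0$.

Define $u(\varepsilon)$ by starting from $u'=u^*$. It is holomorphic in $\varepsilon$ and real for real $\varepsilon$.

For any other starting point, $v=u''-u(\varepsilon)$ satisfies $\|v\|_{2\sigma_0}\le C|\varepsilon|^{2P}$ and $Lv=O(v^2)$, where $L=\Phi'(u(\varepsilon))$. Lemma 5(c) gives $\|v\|_{\sigma-\delta}\le CK\|v\|_\sigma^2$. The same induction then shows that $v=0$. This proves (10).

Let $n\ge4P$ and $|\varepsilon|\le c_1n^{-s}$, with $c_1$ small. Lemma 4 gives $[u^{(n)}-u^*]_{4\sigma_0}\le C|\varepsilon|^{4P}$, uniformly in $n$. So (10) yields
$$\|u-u^{(n)}\|_{2\sigma_0}\le|\varepsilon|^{-P}(Cn^s|\varepsilon|)^n .$$
Use this with $n+4P$ in place of $n$, and estimate the extra $4P$ terms by Lemma 4. This proves (i) for $|\varepsilon|\le c_1(n+4P)^{-s}$. For larger $|\varepsilon|$, (i) follows from boundedness and the bounds on the coefficients. ∎

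Since $\sigma_0$ can be taken arbitrarily small, (10) also proves the uniqueness statement in Theorem 2. It remains to prove (ii).

## 5. Approximate solutions on windows

Let $\Pi_N$ be the projection onto the modes $|\nu|\le N$. Take $K_0=2\|A\|+2$ in the definition of $n(N,r)$.

**Lemma 7.** Let $r$ be small and $N|\omega|r\le1/2$. Let $\Omega\subset\mathbb D_r\setminus\{0\}$ be an open set containing $r/2$. Let $B(\varepsilon)$ be a holomorphic family of operators on $\mathcal A_\sigma$, for $\varepsilon\in\Omega$, with $\|B\|\le C|\varepsilon|$. Then there is a holomorphic function $\Delta$ on $\Omega$ such that
$$|\Delta|\le1,\qquad|\Delta(r/2)|\ge e^{-C'n(N,r)},\qquad\|(\Lambda+\Pi_NB)^{-1}\|\le1/|\Delta| .$$
The inverse is taken on $\Pi_N\mathcal A_\sigma$, at points where $\Delta\ne0$. The constant $C'$ is independent of $N$, $r$, $\sigma$ and $\Omega$.

*Proof.* Call a mode resonant if $|\lambda|\le K_0r$, where $\lambda=\omega\cdot\nu$. The symbol of $\Lambda$ is $(i\lambda/\varepsilon)(1+i\mu\varepsilon\lambda)+A$, and $|\varepsilon\lambda|\le1/2$. On nonresonant modes its inverse therefore has norm at most $1$.

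Let $\Gamma$ equal $\Lambda^{-1}$ on nonresonant modes and $\varepsilon/r$ on resonant modes. Then $\|\Gamma\|\le1$ and $\|\Gamma\Lambda\|\le C$. Define
$$X=(I+\Gamma\Pi_NB)^{-1}\Gamma(\Lambda+\Pi_NB)=I+(I+\Gamma\Pi_NB)^{-1}(\Gamma\Lambda-I).$$
We have $\|X\|\le C_1$ for a constant $C_1\ge1$. The rank of $X-I$ is at most $k=2m\,n(N,r)$. Note that $k\ge1$, since $\nu=0$ is resonant. At most $k$ eigenvalues of $X$ differ from $1$, so $|\det X|\le C_1^k$.

At $\varepsilon=r/2$, estimate (6) gives $\|(\Gamma\Lambda)^{-1}\|\le C$, and hence $\|X^{-1}\|\le C$. Therefore $|\det X(r/2)|\ge C^{-k}$.

Let $Q$ be the characteristic polynomial of $X$ restricted to the range of $X-I$. Then $Q(X)(X-I)=0$ and $|Q(0)|=|\det X|$. Solving this polynomial identity for $X^{-1}$ gives
$$\|X^{-1}\|\le(2C_1)^{k+1}/|\det X| .$$
Finally, $\|(\Lambda+\Pi_NB)^{-1}\|\le2\|X^{-1}\|$. So we may take $\Delta=\frac12(2C_1)^{-k-1}\det X$. ∎

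**Proof of Theorem 2.** Take $\kappa$ and $\mathcal R$ from Lemma 3. Given $\eta\in(0,1)$, we choose first $c$ and then $R_0$ small. The constants $C$ below do not depend on these choices. Let $r\le R\le R_0$ with $R\in\mathcal R$, and write $h=h(r,R)$.

*Parameters.* Put
$$t_j=(3/2)^j\,60P\log(1/r),$$
and let $J$ be the first index with $t_J\ge2ch$. For small $R_0$ we have $1\le J\le C\log(1/r)$ and $t_J\le3ch$. For $0\le j<J$, put
$$\delta_j=\frac{\sigma_0}{6(J-j)^2},\qquad N_j=\frac{t_j}{\delta_j}.$$
Then $3\sum\delta_j<\sigma_0$. Also $N_j\le Cch\le Cc/r$, so Lemma 7 applies when $c$ is small. For $|\varepsilon|>r^2$, the constant in Lemma 5 satisfies $K\le r^{-3P}\le e^{t_j/20}$.

By Lemma 3,
$$\sum_{j<J}\frac{n(N_j,r)}{t_j}\le C\sum_{j<J}\Big(\frac1{t_j}+\frac{r^\kappa}{\delta_j}+\frac{t_j}{h\delta_j^2}\Big)\le C\Big(\frac1{t_0}+r^\kappa J^3+c\Big). \tag{11}$$
For the last term we used $\sum_{i\ge1}i^4(2/3)^i<\infty$. The right-hand side of (11) can be made as small as we wish.

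*Induction.* We construct decreasing windows $\Omega_j$ with barriers $\varphi_j$, and holomorphic families $U_j$ on $\Omega_j$. Each $U_j$ will be admissible at width $s_j=4\sigma_0-3\sum_{i<j}\delta_i$, and will satisfy
$$\|\Phi(U_j)\|_{s_j}\le e^{-t_j}.$$
Start with
$$\varphi_0=\max\Big\{\frac{\log(|\varepsilon|/r)}{\log(1/r)},\,-1\Big\},\qquad\Omega_0=\{r^2<|\varepsilon|<r\},\qquad U_0=u^{(60P+1)} .$$

Given $U_j$, take $B$ and $\xi$ from Lemma 5 with $\delta=\delta_j$. Take $\Delta_j$ from Lemma 7, with $N=N_j$ and width $s_j-\delta_j$. By Lemma 1,
$$\varphi_{j+1}=\max\{\varphi_j+10\,t_j^{-1}\log|\Delta_j|,\,-1\}$$
is a barrier. Lemma 7 and (11) give
$$-\varphi_{j+1}(r/2)\le\frac{\log2}{\log(1/r)}+10C'\sum_{i\le j}\frac{n(N_i,r)}{t_i}\le\eta .$$
So $\Omega_{j+1}$ has defect $\eta$, and in particular it contains $r/2$.

On $\Omega_{j+1}$ we have $|\Delta_j|>e^{-t_j/10}$. Put $y=(\Lambda+\Pi_{N_j}B)^{-1}\Pi_{N_j}\xi$. Then $\|y\|_{s_j-\delta_j}\le Ke^{-0.9t_j}$. The residual is
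$$(\Lambda+B)y-\xi=(I-\Pi_{N_j})(By-\xi).$$
Since $\delta_jN_j=t_j$, its norm at width $s_j-2\delta_j$ is at most $2Ke^{-1.9t_j}$.

Let $U_{j+1}=U_j+v$, with $v$ from Lemma 5. Part (b) of that lemma gives
$$[v]_{s_{j+1}}\le2e^{-0.8t_j},\qquad\|\Phi(U_{j+1})\|_{s_{j+1}}\le6K^3e^{-1.8t_j}\le e^{-t_{j+1}} .$$
The corrections add up to at most $r^{30P}\le|\varepsilon|^{15P}$, so admissibility is preserved. This completes the induction.

*Conclusion.* On $\Omega_J$ we have $\|U_J\|_{2\sigma_0}\le Cr\le\eta$ and $[U_J-u^*]_{3\sigma_0}\le|\varepsilon|^{3P}$. By (10),
$$\|U_J-u\|_{2\sigma_0}\le r^{-2P}e^{-2ch}\le e^{-ch}\qquad\text{on }\Omega_J\cap H_\rho .$$
This is (ii), with $F_r=U_J$. Hence $u\in\mathcal Q(\mathcal R)$. ∎

## 6. Proof of Theorem 3

**(a)** In (5), $y_0$ has degree at most $2$ in $\phi$. The coefficient of $\varepsilon^j$ in $\varepsilon\mathcal N$ has degree at most $j+1$ in $y$ and at most $2$ in $\phi$. By induction, the $k$-th coefficient of $y$ has degree at most $4k+2$ in $\phi$. So $a_k(\phi):=u_k(0)$ is a continuous polynomial of degree at most $4k$.

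The sets $\{\phi:|a_k(\phi)|\le C^kk!^s\text{ for all }k\}$, for $C\in\mathbb N$, are closed. By hypothesis, one of them contains a ball. Chebyshev's inequality for the growth of polynomials, applied on lines, extends the bound with a larger $C$ to the unit ball of the complexified space. Cauchy's estimate then gives
$$\|da_k(0)\|\le C^kk!^s. \tag{12}$$

Let $\lambda=\omega\cdot\nu\neq0$. In (D), put $a=g'(x_0)$. The linear response to $\phi=e^{i\nu\cdot\psi}$, evaluated at $\psi=0$, is $\varepsilon/(i\lambda+\varepsilon(a-\lambda^2))$. Thus (12) gives
$$|\lambda|^{-1}|a/\lambda-\lambda|^{k-1}\le e^{\sigma|\nu|}C^kk!^s .$$
Taking $k=\lceil|\nu|\rceil+1$ yields $|a/\lambda-\lambda|\le C|\nu|^s$. Small values of $\lambda$ give the Diophantine inequality. Large multiples of a fixed $\nu$ give $s\ge1$.

In (H), take $\phi=e^{i\nu\cdot\alpha}\sin(\beta_1-\beta_{0,1})$. The linear response of $u_\beta(0)$ is $\varepsilon^2(\lambda^2-\varepsilon^2\overline W''(\beta_0))^{-1}e_1$, where $e_1$ is the first coordinate vector. Its coefficient of $\varepsilon^{2k}$ has norm at least $c^k|\lambda|^{-2k}$. Taking $k=\lceil|\nu|\rceil$ and using (12) gives $|\lambda|^{-1}\le C|\nu|^s$.

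By Dirichlet's theorem, the Diophantine inequality forces $s\ge d-1$. The last assertions of (a) follow on taking $s=0$ and $s=1$.

**(b)** We use only four of the frequencies, so assume $d=4$. Almost every $\omega$ is Diophantine with every exponent $\tau>3$. Fix such an $\omega$.

For large $X$, the convex body
$$\mathcal K=\{x\in\mathbb R^4:\ |x|\le X,\ |\omega\cdot x|\le X^{-3}\}$$
has volume comparable to $1$. Its first successive minimum is at least $X^{-o(1)}$. By Minkowski's second theorem, its last minimum is at most $X^{o(1)}$. Hence $\mathbb Z^4+X^{o(1)}\mathcal K=\mathbb R^4$.

Take $X=j^{0.9}$. For each $j\ge j_0$ we obtain $\nu_j\in\mathbb Z^4$ with
$$|\nu_j|\le j,\qquad\lambda_j:=\omega\cdot\nu_j=j^{-3/2}+O(j^{-2.6}).$$
Put $\mu_j=1/\lambda_j-\lambda_j$. Then $\mu_j^2=t_j^3$ with $t_j=j+o(1)$. Increase $j_0$ so that $|t_j-j|\le1/4$. All sums and products below run over indices at least $j_0$.

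Define
$$F(\gamma)=\prod_j\frac{\mu_j^2}{\mu_j^2+\gamma^2},\qquad A_j=\mu_j^2\prod_{k\ne j}\Big(1-\frac{\mu_j^2}{\mu_k^2}\Big)^{-1}.$$
The function $\log|1-t^{-3}|$ is integrable on $(0,\infty)$ and monotone on each side of $t=1$. Comparison with Riemann sums gives
$$\frac1j\sum_{k\ne j}\log\Big|1-\frac{t_j^3}{t_k^3}\Big|\longrightarrow\int_0^\infty\log|1-t^{-3}|\,dt=\frac\pi{\sqrt3}>1 .$$
Thus $|A_j|\le Ce^{-j}$. The partial-fraction coefficients of the partial products of $F$ are bounded in modulus by $|A_j|$ and converge to $A_j$. By dominated convergence,
$$F(\gamma)=\sum_j\frac{A_j}{\mu_j^2+\gamma^2}\qquad(\gamma\in\mathbb R).$$

Now take the real-analytic forcing
$$f(\psi)=\sum_j\frac{A_j\lambda_j^2}{1-\lambda_j^2}\cos(\nu_j\cdot\psi).$$
With $\gamma=1/\varepsilon$, the response solution satisfies
$$x(0)=\sum_j\frac{A_j\lambda_j^2}{1-\lambda_j^2}\operatorname{Re}\frac1{1-\lambda_j^2+i\gamma\lambda_j}=F(\gamma).$$
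By the product formula, this is positive and is $O(\varepsilon^n)$ for every $n$. By Proposition 6, its asymptotic series is $\hat u(0)$. Hence $\hat u(0)=0$. ∎

## 7. Proof of Theorem 4

Write $\Theta=\sum\Theta_kz^k$, and let $\tau$ be a Diophantine exponent of $(1,\alpha)$.

*The Siegel–Bryuno estimate.* We need the classical bound in a truncated form, for complex $q$. Suppose that $b_l\ge0$, and that $|q^j-1|\ge e^{-b_l}$ whenever $1\le j\le2^l$ and $0\le l\le J$. Then
$$|\Theta_k|\le C^k\exp\Big(4k\sum_{l\le J}2^{-l}b_l\Big)\qquad(k\le2^J). \tag{13}$$

To see this, expand the recursion for $\Theta_k$. This gives $|\Theta_k|\le C^k\max\prod_v|q^{k_v-1}-1|^{-1}$. The maximum is over rooted trees with $k$ leaves in which each internal vertex $v$ has at least two children, and $k_v$ is the number of leaves below $v$.

For $t\le1/3$, mark the vertices whose divisor has modulus less than $t$. Let $n$ be the least $j\ge1$ with $|q^j-1|<3t$. A marked vertex has $k_v>n$. If $w$ is a marked proper descendant of a marked vertex $v$, then $k_v-k_w\ge n$. Hence the marked vertices with at most one maximal marked proper descendant account for disjoint sets of at least $n$ leaves. The other marked vertices are no more numerous. So at most $2k/n$ vertices are marked.

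If $2^{l-1}<n\le2^l$ with $l\le J$, then $3t>e^{-b_l}$. Integrating the number of marked vertices against $dt/t$ proves (13).

*Condition (i).* For $|\varepsilon|\le c_0j^{-\tau-1}$ we have $|q^j-1|\ge cj^{-\tau}$. At the other points of $H_1$, the inequality $\operatorname{Re}\varepsilon\ge|\varepsilon|^2$ gives $|q^j-1|\ge cj^{-2\tau-2}$.

By (13), $|\Theta_k|\le C^k$ on $H_1$ and on a disc of radius $ck^{-\tau-1}$ about $0$. The Taylor remainder of $\Theta_k$ of order $n$ is therefore at most $C^k(Ck^{\tau+1}|\varepsilon|)^n$ on $H_1$. Multiplying by $|z|^k$, with $z$ small, and summing over $k$ gives (i) with $s=\tau+1$.

*Condition (ii).* Fix a small $c>0$. For small $r$, choose $J$ with $c/r\le2^J<2c/r$. Let $l_0$ be the least $l$ with $c_02^{-l(\tau+1)}<r$. Then $2^{-l_0}\le Cr^{1/(\tau+1)}$.

For $l_0\le l\le J$, let $Z_l$ be the set of points $2\pi i(\alpha-a/j)$ in $\mathbb D_{2r}$, with $a\in\mathbb Z$ and $1\le j\le2^l$. Distinct fractions of this kind differ by at least $4^{-l}$, so $\#Z_l\le1+Cr4^l$. Put
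$$\beta_l=\frac{2^l}{(J+1-l)^2},\qquad\varphi=\max\Big\{-1,\ \sum_{l=l_0}^J\frac1{\beta_l}\sum_{\zeta\in Z_l}\log\frac{|\varepsilon-\zeta|}{3r}\Big\}.$$
This is a barrier on $\mathbb D_r$. The points $\zeta$ are imaginary, so
$$-\varphi(r/2)\le\log6\sum_l\frac{\#Z_l}{\beta_l}\le C\big(r^{1/(\tau+1)}J^2+c\big).$$
The right-hand side is at most $\eta$ when $c$ and $r$ are small.

On the window $\{\varphi>-1\}$, the hypothesis of (13) holds with $b_l=C(l+1)$ for $l<l_0$, and with $b_l=\beta_l+\log(C/r)$ for $l\ge l_0$. The sum $\sum2^{-l}b_l$ is bounded independently of $r$ and $c$. Hence, for all $z$ in a fixed small disc, $|\Theta_kz^k|\le2^{-k}$ on the window for $k\le2^J$, and on $H_1$ for all $k$.

Put $F_r=\sum_{k\le2^J}\Theta_kz^k$. On $H_1$ it differs from $\Theta(z)$ by at most $2^{-c/r}$. By dominated convergence, the supremum of $|F_r-a_0|$ on the window tends to zero with $r$. This proves (ii) with $\kappa=1$.

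The linearized equation corresponds to trees with a single internal vertex, so the same proof applies to it. ∎
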